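\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ques}[theorem]{Question}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title[Embeddings of $\CC^d$ into algebraic groups]{Uniqueness of Embeddings of Affine Spaces into Algebraic Groups in the Metastable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected affine algebraic group without non-trivial characters that is not a simple group of orthogonal or symplectic type, and let $B$ be a Borel subgroup. We show that two embeddings of $\CC^d$ into $G$ differ by an automorphism of the variety $G$ if $d\le\dim B-\kappa$ and $3d\le 2\dim G-\kappa$, where $\kappa$ is an absolute constant.
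\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Embeddings are closed, and automorphisms of an algebraic group are automorphisms of its underlying variety. Two morphisms $f,f'\colon X\to G$ are \emph{equivalent}, written $f\sim f'$, if $f'=\varphi\circ f$ for an automorphism $\varphi$ of $G$. We write $G^u$ for the subgroup generated by the unipotent elements of $G$.

Feller and van Santen \cite{FvS} proved that all embeddings of $\CC$ into a connected affine algebraic group are equivalent, except possibly when the group is, as a variety, a torus times $\CC^3$, $\SL_2$ or $\PSL_2$. We replace the line by affine spaces whose dimension may exceed half the dimension of the group.

\begin{theorem}\label{main}
There is an absolute constant $\kappa$ with the following property. Let $G$ be a connected affine algebraic group such that $G^u$ is not a simple group of orthogonal or symplectic type, and let $B$ be a Borel subgroup of $G^u$. If
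\[
d\le \dim B-\kappa\quad\text{and}\quad 3d\le 2\dim G^u-\kappa ,
\]
then any two embeddings of $\CC^d$ into $G$ are equivalent.
\end{theorem}

We have $2\dim B=\dim G^u+\rank G^u+\dim R_u(G)$. Moreover $3\dim B\le2\dim G$ for semisimple $G$. This gives two special cases.

\begin{corollary}
All embeddings of $\CC^d$ into $G$ are equivalent if
\begin{enumerate}[(i)]
\item $G$ is semisimple, not simple of orthogonal or symplectic type, and $\dim G\ge 2d-\rank G+2\kappa$; or
\item $G=H\times\CC^m$, where $H$ is any connected affine algebraic group without non-trivial characters, $m>\dim H$, and $2\dim G\ge 3d+3\kappa$.
\end{enumerate}
\end{corollary}

For example, $\CC^d$ embeds uniquely into the $3r$-dimensional group $(\SL_2)^r$ for $d\le2r-\kappa$.

We compare this with earlier work. Following Jelonek \cite{Jel}, Kaliman \cite{Ka91} and Nori and Srinivas \cite{Sr} showed that a smooth affine $d$-fold embeds uniquely into $\CC^n$ for $n\ge2d+2$. This is the range in which a general projection along a line creates no double points. Fedorov \cite{Fed} recently showed that the bound is optimal for arbitrary smooth affine $d$-folds. Thus Theorem~\ref{main} has to use special properties of $\CC^d$. Its second inequality is, up to the constant, Haefliger's metastable range from differential topology \cite{Hae}.

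For groups other than $\CC^n$, Kaliman \cite{Ka20} proved that $\CC^d$ embeds uniquely into $\SL_n$ for $d\le n/3-1$. Kaliman and Udumyan \cite{KU} extended the theorem of Feller and van Santen to infinitesimal neighbourhoods of lines. Some condition on $d$ is needed: there are non-equivalent embeddings of $\CC^2$ into $\SL_2$ \cite{BvS}, and the recent preprint \cite{OAI} constructs non-equivalent embeddings of $\CC^3$ into $\CC^4$.

We have not optimized $\kappa$, and the theorem says nothing about groups of small dimension. We do not prove that either inequality is necessary. The simple groups of orthogonal or symplectic type are excluded only because of Proposition~\ref{split}. For such a group $G$, the theorem still applies to $G\times\CC$. The following remains open here.

\begin{ques}
Does the inequality $d\le\dim B-\kappa$ alone suffice, for every $G$?
\end{ques}

\subsection{Tools for the proof of Theorem~\ref{main}}

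As in \cite{Ka91,Sr,FvS}, we move embeddings by shears along the fibers of quotient maps (Section~\ref{s.auto}). For $d\ge2$ the restriction of a quotient map to $\CC^d$ need not be finite. Section~\ref{s.finite} provides a Noether normalization for groups that repairs this. It combines Nagata's trick of substituting high powers with degeneration to Borel-invariant subvarieties, as in \cite{Hir,FMSS}, and it is the source of the first inequality. For curves, related properness results appear in \cite{KU}. General position is supplied by the transversality results of \cite{AFKKZ,Ka20} (Section~\ref{s.generic}).

\subsection{Outline of the proof of Theorem~\ref{main}}

We extend the two embeddings to finite morphisms $\CC^d\times\CC^2\to G$ and join these by a chain of multiplications with values in small subgroups (Section~\ref{s.chains}). Because of double points, the links of the chain are not induced by automorphisms. We then restrict the chain to the graph of a morphism $\tau\colon\CC^d\to\CC^2$ and store the values of $\tau$ in a four-dimensional vector subgroup, called a register. For suitable $\tau$ this separates the double points that matter, and every link becomes a composition of automorphisms (Section~\ref{s.marked}). In Section~\ref{s.proof} we construct $\tau$. The second inequality ensures that the requirements on $\tau$ concern disjoint subsets of $\CC^d$.

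\subsection{Overview of the appendices}

Appendix~\ref{a.push} contains the degeneration argument. Appendix~\ref{a.rows} contains a lemma on unimodular rows used in the construction of $\tau$.

\section{Notation and generalities on algebraic groups and their quotients}

As a variety, $G$ is the product of a torus, $R_u(G)$ and the semisimple group $G^u/R_u(G)$; see \cite[\S8]{FvS}. Morphisms from $\CC^d$ to a torus are constant. So from now on we assume that
\[
G=(\CC^+)^m\times G_{ss}\quad\text{with $G_{ss}$ semisimple or trivial,}
\]
and that $G$ and $d$ satisfy the hypotheses of Theorem~\ref{main}. We fix a model of $G$ and a maximal torus over $\QQ$. All subgroups below are defined over $\QQ$. We write $\beta(H)$ for the dimension of a Borel subgroup of $H$. The symbol $O(1)$ denotes a quantity bounded independently of $G$, $d$ and $\kappa$, and $\kappa$ is taken large compared with the finitely many such bounds that occur. Put
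\[
Z=\CC^d,\qquad T=\CC^2,\qquad S=Z\times T,
\]
with coordinates $(z,t)$. The subvarieties $Z\times\{t\}$ are the \emph{levels} of $S$.

\subsection{Blocks and registers}

The \emph{factors} $G_j$ of $G$ are the $m$ copies of $\CC^+$ and the simple normal subgroups of $G_{ss}$. We represent the simply connected cover of $G_j$ by unipotent $2\times2$ matrices, by the standard representation, or by the adjoint representation, according as $G_j$ is $\CC^+$, classical or exceptional. Each $g\in G$ then determines matrices $g_j$ up to roots of unity. A suitable power of any minor of $g_j$ is a regular function on $G$.

A \emph{block} is a factor $\CC^+$ or the image of a root homomorphism $\SL_2\to G$. It is \emph{long} if it is a factor $\CC^+$ or belongs to a long root. An \emph{elementary subgroup} is a factor $\CC^+$ or a root subgroup; we regard it as a homomorphism $u\colon\CC^+\to G$. A block in a classical factor moves at most four vectors of the standard weight basis. Two blocks are \emph{disjoint} if they lie in different factors, or lie in one classical factor and move disjoint sets of basis vectors. Disjoint blocks commute.

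A \emph{standard subgroup} is a product $M$ of at most eleven pairwise disjoint blocks. There are finitely many of these, and each $G/M$ is affine. A \emph{register} is a product $R\cong\CC^4$ of elementary subgroups of four pairwise disjoint long blocks. The product of these blocks is denoted by $M(R)$. Disjointness of registers or standard subgroups refers to their blocks.

A product of factors is \emph{roomy} if, given any twenty blocks, it contains twenty pairwise disjoint long blocks disjoint from them. A product of factors that is not roomy has dimension $O(1)$. In particular $G$ is roomy.

\begin{lemma}\label{cent}
If a product of factors $G'$ contains a register $R$, then it contains a subgroup $H_0=H_0^u$ that centralizes $R$ and satisfies $\beta(H_0)\ge\beta(G')-O(1)$.
\end{lemma}

\begin{proof}
Only the at most four factors that meet $R$ need to be changed. Omit those that are $\CC^+$ or exceptional. In $\SL_n$, the root subgroup of $e_i\otimes e_k^*$ is centralized by the stabilizer of $e_i$ and $e_k^*$. In an orthogonal or symplectic factor, the images of our long root vectors span an isotropic subspace of dimension at most eight, whose pointwise stabilizer centralizes them. In each case the stabilizer contains the unipotent radical of a parabolic subgroup of corank $O(1)$, and all simple factors of its Levi subgroup except some of total dimension $O(1)$.
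\end{proof}

A \emph{letter} is a morphism from $S$ to a block.

\begin{lemma}\label{letters}
Every morphism $w\colon S\to G$ is a product of letters, defined over any algebraically closed field of definition of $w$. If $w=1$ on $Z\times\{0\}$, the letters can be chosen with the same property.
\end{lemma}

\begin{proof}
Lift $w$ to the simply connected cover and treat each factor separately. There is nothing to prove for $\CC^+$ and $\SL_2$. For a simply connected Chevalley group of rank at least two, the points over a polynomial ring $A$ over a field form the elementary group $E(A)$ \cite{Sus,Sta}. Since $A\to A/(t_1,t_2)$ splits, an element that is trivial modulo $J=(t_1,t_2)$ lies in the relative elementary group $E(A,J)$. This group is generated by the elements $u_{-\alpha}(a)u_\alpha(b)u_{-\alpha}(-a)$ with $a\in A$ and $b\in J$ \cite{Vas}.
\end{proof}

\subsection{Bounded points}

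Let $K$ be the field of Puiseux series, with valuation ring $\oo$, maximal ideal $\mathfrak m$ and absolute value $|\cdot|$. A $K$-point of an affine variety is \emph{bounded} if it is an $\oo$-point. Its \emph{size} is the maximum of $1$ and the absolute values of a fixed finite set of coordinates. By the valuative criterion, a morphism of affine varieties is finite if and only if every $K$-point with bounded image is bounded. If $G/M$ is affine, then $gM$ is bounded if and only if $g\in G(\oo)M(K)$, because $G\to G/M$ is smooth and surjective.

\subsection{Quotients and double loci}

Let $N\subseteq G\times G$ be a closed subgroup that acts freely and properly on $G$ by left and right multiplication. We write $G/N$ for the quotient, a separated algebraic space. Subgroups of $G$ act on the right unless stated otherwise.

A morphism $F\colon X\to G$ from an affine variety is \emph{finite modulo $N$} if $X\to G/N$ is finite, that is, if $N\times X\to G$ is finite. The image of $X$ in $G/N$ is then affine, by Chevalley's theorem \cite[III.4.1]{Kn}. Let $A_N(F)\subseteq\CC[X]$ be its coordinate ring. This ring grows when $N$ shrinks, and it is unchanged when $F$ is multiplied by a morphism $X\to N$.

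Suppose $N=N'\times E$ with $E$ a vector group acting on the right. The principal $E$-bundle $G/N'\to G/N$ is trivial over the image of $X$. Hence there is $x\colon X\to E$ such that
\begin{equation}\label{slice}
A_{N'}(F\rho)=A_N(F)[x+\rho]\quad\text{for all }\rho\colon X\to E ,
\end{equation}
where adjoining a vector means adjoining its coordinates.

A finite subscheme of $X$ is \emph{contracted modulo $N$} if it maps to a reduced point of $G/N$. The \emph{double locus} $\Delta_N(F)$ is the union of the supports of the contracted subschemes of length two. It is the zero set of the conductor of $A_N(F)$ in $\CC[X]$. For $X=S$, the \emph{level double locus} $\Delta^=_N(F)$ is defined in the same way, using only subschemes contained in a level. It is the zero set of the conductor of $A_N(F)[t]$.

\section{Construction of automorphisms}\label{s.auto}

The next lemma is a version of the shearing-tool of \cite{FvS}.

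\begin{lemma}\label{shear}
Let $r\colon Z\to G$ be finite modulo a subgroup $M\subseteq G$ with $G/M$ affine. Let $N$ be $M$ or a unipotent subgroup of $M$. If $\mu\colon\CC^l\to N$ is a morphism and $a_1,\dots,a_l\in A_N(r)$, then $r\sim r\cdot\mu(a_1,\dots,a_l)$. The analogous statement holds for left multiplication.
\end{lemma}

\begin{proof}
The quotient $G/N$ is quasi-affine, so it is open in an affine variety $Q$ to which $G/N\to G/M$ extends. The morphism $Z\to Q$ is finite and thus has closed image. Hence $a_i=\tilde a_i\circ r$ with $\tilde a_i\in\CC[G]^N$. Use the automorphism $g\mapsto g\,\mu(\tilde a_1(g),\dots,\tilde a_l(g))$.
\end{proof}

To bring a letter into the form required here, we clear denominators as in \cite{Qu,Sus}.

\begin{lemma}\label{denom}
Let $w\colon Z\times T\to N$ be a morphism to an affine algebraic group with $w(z,0)=1$, and let $J\subseteq\CC[Z]$ be an ideal. For large $n$ and every $\tau\colon Z\to T$ with coordinates in $J^n$, we have $w(z,\tau(z))=\mu(a_1,\dots,a_l)$ for a morphism $\mu\colon\CC^l\to N$ and some $a_i\in J$.
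\end{lemma}

\begin{proof}
Put $\tilde w(z,t,t')=w(z,t)^{-1}w(z,t+t')$. This equals $1$ for $t'=0$. So for large $q$ the map $(z,t,t',s)\mapsto\tilde w(z/s,t/s,s^{q-1}t')$ is regular along $s=0$ as well. Let $s_1,\dots,s_k$ generate $J$. For $n\ge kq$ we can write $\tau=\sum s_i^q\eta_i$. Let $\tau^{(i)}$ be the partial sums. Then $w(z,\tau)$ is the product of the values of our map at the tuples $(s_iz,s_i\tau^{(i-1)},s_i\eta_i,s_i)$, whose entries lie in $J$.
\end{proof}

\section{Finite projection results}\label{s.finite}

A \emph{word} in $H$ is a curve $\lambda\mapsto u_l(p_l(\lambda))\cdots u_1(p_1(\lambda))$, where the $u_i\colon\CC^+\to H$ are homomorphisms and the $p_i$ are polynomials without constant term. It is \emph{elementary} if all $u_i$ are. The following lemma is proved in Appendix~\ref{a.push}.

\begin{lemma}\label{push}
Let $H=H^u\subseteq G$, and let $W\subseteq G$ be closed with $\dim W<\beta(H)$. There is a word $\gamma$ in $H$, defined over $\QQ$, such that $\gamma(\lambda)W(K)$ contains no bounded point when $\lambda\in K$ is unbounded. If $H$ is a product of factors, $\gamma$ can be taken elementary. The same holds for right multiplication.
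\end{lemma}

Note that $\gamma$ is defined over $\QQ$ even if $W$ is not.

\subsection{Twisting}

Let $X$ be an affine variety with $\dim X\le d+2$. Consider finitely many pairs $(F_i,N_i)$, where $F_i\colon X\to G$ and $N_i\subseteq G\times G$ has dimension $O(1)$. Call $x\in X(K)$ \emph{critical} for $F_i$ if the $N_i(K)$-orbit of $F_i(x)$ contains a bounded point.

\begin{lemma}\label{twist}
Let $H=H^u$ satisfy $\beta(H)\ge\beta(G)-O(1)$, and suppose its right action commutes with every $N_i$. Let $b_1,\dots,b_l\in\QQ[G]^H$. There is an automorphism $\psi(g)=g\,\gamma_1(b_1(g))\cdots\gamma_l(b_l(g))$ over $\QQ$, with words $\gamma_k$ in $H$, such that the following holds. If $x$ is critical for $\psi F_i$, then all $b_k(F_i(x))$ are bounded. In particular $\psi F_i(x)\in F_i(x)H(\oo)$, and $x$ is critical for $F_i$.
\end{lemma}

\begin{proof}
For $l=1$ apply Lemma~\ref{push} to the closure of $\bigcup_iN_i\cdot F_i(X)$, which has dimension at most $d+O(1)<\beta(H)$. The resulting automorphism preserves all $b_k$, so we can iterate.
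\end{proof}

\begin{lemma}\label{chase}
Let $G_j$ be a factor, and let $H_0=H_0^u$ be a subgroup of the product of the other factors with $\beta(G_jH_0)\ge\beta(G)-O(1)$. Suppose the right action of $G_jH_0$ commutes with every $N_i$. Then there is a composition $\psi$ of automorphisms as in Lemma~\ref{twist}, with $H\subseteq G_jH_0$ and with the $b_k$ depending only on $g_j$, such that $(\psi F_i(x))_j$ is bounded whenever $x$ is critical for $\psi F_i$.
\end{lemma}

\begin{proof}
If $G_j$ is $\CC^+$ or exceptional, take $H=H_0$ and let the $b_k$ be the entries of $g_j$. Otherwise we apply Lemma~\ref{twist} repeatedly with $H=P^uH_0$, where $P\subseteq G_j$ is parabolic of corank at most three, and with powers of minors as the functions $b_k$.

In type $A$, at the $k$-th step let $P$ stabilize $\CC e_k\subseteq\langle e_1,\dots,e_k\rangle$ and use the entries of the $k$-th column. By induction, after this step the first $k$ columns are bounded at all critical points.

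Now let $G_j$ be orthogonal or symplectic, acting on $\CC^n$. For a matrix $g$ of this group over $K$, define subspaces $V_-(g)\subseteq V_0(g)$ of $\CC^n$. They consist of the reductions of the vectors $v\in\oo^n$ with $gv\in\mathfrak m^{\oplus n}$ and with $gv\in\oo^n$, respectively. Since $g$ preserves the form, $V_-\perp V_0$. Since $\det g=1$, the elementary divisors of $g$ show that $V_-\ne0$ if $g$ is unbounded. For a subspace $E\subseteq\CC^n$, the elementary divisors of $g|_E$ show:
\begin{equation}\label{dich}
\text{if the maximal minors of $g|_E$ are bounded, then $E\cap V_-\neq0$ or $E\subseteq V_0$.}
\end{equation}
Fix a maximal isotropic flag $0=E_0\subset\dots\subset E_r$. For $k=r,\dots,0$ we arrange that at every critical point either $g_j$ is bounded or $V_-(g_j)\cap E_k\ne0$. For $k=0$ this is the lemma.

For $k=r$ let $P$ stabilize $E_r$ and use the maximal minors on $E_r$. By \eqref{dich} the claim follows, since $E_r\subseteq V_0$ forces $V_-\subseteq E_r$.

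To pass from $k$ to $k-1$, choose an isotropic space $E=E_{k-1}\oplus\CC v$ with $v\not\perp E_k$. Let $P$ stabilize $E_{k-1}\subset E$ and use the maximal minors on $E$. Suppose that at a point which remains critical, $V_-$ meets $E_k$ but not $E_{k-1}$. By \eqref{dich}, $V_0$ contains a vector of $E\setminus E_{k-1}$. This contradicts $V_-\perp V_0$. Finally, the condition $V_-\cap E_{k-1}\ne0$ is preserved under right multiplication by $H(\oo)$.
\end{proof}

\begin{proposition}\label{noether}
If $F\colon X\to G$ is finite, there is an automorphism $\psi$ over $\QQ$ such that $\psi F$ is finite modulo every standard subgroup.
\end{proposition}

\begin{proof}
After composing with inversion, we may let the standard subgroups act on the left. Apply Lemma~\ref{chase} to each factor in turn, with $H_0$ the product of the other factors. A component that is bounded at all critical points remains so. In the end $\psi F(x)$ is bounded for every critical $x$, and hence so is $x$.
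\end{proof}

\subsection{Splitting a left multiplication}

We define a product of factors $G'$ according to three cases, which are exhaustive under our hypotheses.
\begin{enumerate}[(I)]
\item $G$ is simple of type $A$. Put $G'=G$.
\item $G$ has several factors, and the product of all but any one of them is roomy. Put $G'=G$.
\item $G$ has several factors, and for one of them, which we call $G'$, the product of the others is not roomy.
\end{enumerate}
In all cases $G'$ is roomy and $\dim G'\ge\dim G-O(1)$.

\begin{proposition}\label{split}
Let $u$ be an elementary subgroup of $G'$, and fix three blocks. There are a register $R$ disjoint from these blocks, subgroups $L_1,L_2$ of dimension at most three with affine quotients, and a homomorphism $u'\colon\CC^+\to L_2$ with $u'(\lambda)u(\lambda)\in L_1$, such that the following holds.

The groups $N_i=L_i\times R$, with $L_i$ acting on the left, act freely and properly. For any $F_1,F_2\colon S\to G$ that are finite modulo $R$, there is an automorphism $\psi$ over $\QQ$ that commutes with the left action of $u$ and the right action of $R$, and such that $\psi F_i$ is finite modulo $N_i$ for $i=1,2$.
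\end{proposition}

\begin{proof}
In cases (II) and (III), choose a factor $G_j$ that does not contain $u$. Choose $R$ in the product of the factors other than $G_j$, which is roomy. Let $L_2$ be a block of $G_j$ with elementary subgroup $u'$. If $u$ and $u'$ are both root subgroups, let $L_1$ be the image of the product of their root homomorphisms. Otherwise let $L_1=\{u'(\lambda)u(\lambda)\}$; its quotient is affine because it projects isomorphically onto a factor $\CC^+$.

An element $\sigma\in L_i(K)$ is bounded if $\sigma_j$ is, and a unipotent element of $L_i$ with trivial $j$-th component is trivial. So $N_i$ acts freely and properly. Take $\psi$ from Lemma~\ref{chase}, with $H_0$ from Lemma~\ref{cent}. It commutes with $u$ and $R$. Suppose $\sigma\,\psi F_i(s)\rho$ is bounded, with $(\sigma,\rho)\in N_i(K)$. Then $(\psi F_i(s))_j$ is bounded, hence so is $\sigma$. As $\psi F_i$ is finite modulo $R$, also $s$ and $\rho$ are bounded.

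In case (I), choose any $R$ disjoint from the given blocks. Take six pairwise disjoint blocks disjoint from that of $u$. Let $L_2$ be the image of the product of their root homomorphisms, with $u'$ the image of the upper unipotent subgroup. Define $L_1$ by including the block of $u$ as a seventh. For unipotent $\sigma\ne1$ in $L_i$ the matrix $\sigma-1$ has rank at least six, while $\rho-1$ has rank at most four for $\rho\in R$. So $N_i$ acts freely.

Left multiplication by $u$ changes one row of $g$, and right multiplication by $R$ changes four columns. Let $g^\circ$ be the remaining submatrix. If $g^\circ$ and $\sigma g\rho$ are bounded, then $g\rho$ is the sum of a bounded matrix and a matrix of rank at most five. The same then holds for $\sigma^{-1}$. An unbounded element of $L_i(K)$ has at least six unbounded elementary divisors, so $\sigma$ is bounded. In particular $N_i$ acts properly.

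It remains to make $g^\circ$ bounded at all critical points. Number the basis so that $R$ adds multiples of the first four columns to the last four. For $k=1,\dots,n-4$ apply Lemma~\ref{twist} to powers of the entries of the $k$-th column of $g^\circ$. Take $H=P^u$, where $P$ fixes $e_1,\dots,e_4,e_k$ and $e_{n-3}^*,\dots,e_n^*$ and stabilizes $\langle e_1,\dots,e_k\rangle$. This group centralizes $R$, and $\beta(H)\ge\beta(G)-O(1)$. After the $k$-th step the first $k$ columns of $g^\circ$ are bounded at all critical points. We conclude as before.
\end{proof}

\section{General position results}\label{s.generic}

A tuple of complex numbers is \emph{generic} over a subfield $k$ if its entries are algebraically independent over $k$.

Let $\zeta$ be a scheme of length at most three. The variety $G$ is flexible and carries a volume form. By \cite[Theorems 0.1 and 4.14, Remark 4.16]{AFKKZ}, its special automorphism group is infinitely transitive and realizes all volume preserving jets at finitely many points. As the tangent spaces of $\zeta$ have dimension less than $\dim G$, this group acts transitively on the embeddings $\zeta\to G$.

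By \cite[Proposition 1.16]{AFKKZ}, see also \cite[Propositions 1.7 and 1.10]{Ka20}, there are therefore an algebraic family of automorphisms $\theta_a$, $a\in\CC^p$, and a dense open set $U\subseteq\CC^p$ with the following property. For every such $\zeta$ and every embedding $x\colon\zeta\to G$, the morphism $U\to\Hom(\zeta,G)$, $a\mapsto\theta_a\circ x$, is smooth. All fields $k$ below contain $\QQ$ and a countable field of definition of $\theta$ and $U$.

\begin{lemma}\label{gen1}
Let $F_0\colon S\to G$ be a morphism, and let $(\Phi_s)_{s\in S}$ be an algebraic family of automorphisms of $G$. Let $\ell\in\{2,3\}$, and let $X\subseteq\Hilb^\ell(S)$ be a locally closed set of subschemes that are embedded by $F_0$. Suppose these data are defined over $k$ and $a$ is generic over $k$. Then the members of $X$ contracted modulo $N$ by $s\mapsto\Phi_s(\theta_aF_0(s))$ form a subscheme of dimension at most
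\[
\dim X-(\ell-1)(\dim G-\dim N).
\]
It is smooth if $X$ is smooth.
\end{lemma}

\begin{proof}
Let $\mathcal H\to X$ be the smooth scheme with fibers $\Hom(\zeta,G)$. The morphism $U\times X\to\mathcal H$ given by the formula is smooth. The contracted morphisms form a subscheme of $\mathcal H$ that is smooth over $X$ and has codimension $(\ell-1)\dim G/N$. Take its preimage and pass to the generic fiber over $U$, using generic smoothness.
\end{proof}

\begin{lemma}\label{gen2}
There is a family of elementary words $\varepsilon_c(\lambda)=\prod_iu_i(c_i\lambda+c_i'\lambda^2)$ in $G'$ with the following property. Let $b\in\CC[S]$, $h\colon S\to G'$ and $F_0\colon S\to G$. Let $X\subseteq\Hilb^2(S)$ be a locally closed set of subschemes that $b$ embeds into $\CC^*$. Suppose these data are defined over $k$ and $c$ is generic over $k$. Then the members of $X$ contracted by $h\,\varepsilon_c(b)F_0$ modulo a subgroup $N\subseteq G$ form a set of dimension at most $\dim X-\dim G'+\dim N$.
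\end{lemma}

\begin{proof}
For $\zeta$ of length two, $\Hom(\zeta,G')$ is $G'\times G'$ or the tangent group of $G'$. It is generated by the subgroups $u(\CC[\zeta])$ with $u$ elementary. So some product map $\CC[\zeta]^l\to\Hom(\zeta,G')$ is dominant, and hence generically smooth. Repeating it often enough, we get a product map that is smooth outside a set of codimension greater than $2\dim S$.

For $\zeta\in X$, the functions $b$ and $b^2$ form a basis of $\CC[\zeta]$. So $c\mapsto\varepsilon_c(b)|_\zeta$ is this product map up to a linear change of coordinates. The elements of $\Hom(\zeta,G')$ that lead to contraction have codimension at least $\dim G'-\dim N$. Now count the dimension of the set of pairs $(\zeta,c)$.
\end{proof}

Call a subset of $S$ or $Z$ \emph{small} if its dimension is at most $2d-\dim G+O(1)$. We have $\dim\Hilb^\ell(S)=\ell(d+2)$ for $\ell\le3$. The subschemes of length two that meet a closed set $P$ form a family of dimension at most $\dim P+d+2$. Since $3d\le2\dim G-\kappa$, both lemmas have the following consequence when $\dim N=O(1)$.
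\begin{quote}
$(*)$ The contracted subschemes of length two in $X$ sweep out a small set, and they miss every given small closed set defined over $k$.
\end{quote}

\section{Chains of finite morphisms}\label{s.chains}

A \emph{node} is a pair $(F,R)$, where $R$ is a register and $F\colon S\to G$ is finite modulo $M(R)$. A \emph{chain} is a finite sequence of nodes in which neighbours are related, in either order, by one of the following \emph{links}.
\begin{enumerate}[(L1)]
\item $(F,R)$ and $(F,\tilde R)$, where $R$ and $\tilde R$ are disjoint and $F$ is finite modulo $M(R)M(\tilde R)$.
\item $(F,R)$ and $(Fw,R)$, where $w$ is a letter with values in a block $L$ disjoint from $R$, and $F$ is finite modulo $L\,M(R)$.
\item $(F_1,R)$ and $(F_2,R)$, where $F_2=u(\phi)F_1$ with $\phi\in\CC[S]$, and $u$, $R$, $N_i$, $\psi$ are as in Proposition~\ref{split}.
\end{enumerate}
The \emph{pairs} of a chain are its nodes, together with $(F,R\times\tilde R)$ for each link (L1), $(F,L\times R)$ for each link (L2), and $(\psi F_i,N_i)$, $i=1,2$, for each link (L3). A chain is \emph{based} if all its letters $w$ and $u(\phi)$ equal $1$ on $Z\times\{0\}$.

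Fix a product $M_0$ of two disjoint long blocks. Fix also a block $L_0$ with elementary subgroup $h$, and a register $R$, such that $M_0$, $L_0$ and $R$ are pairwise disjoint. Let $\mathcal M$ be the set of products of at most nine pairwise disjoint blocks that are disjoint from $M_0$.

\begin{proposition}\label{chain}
Let $F,F'\colon S\to G$ be finite modulo every $M\in\mathcal M$ and defined over a countable algebraically closed field $k$. Then there is a chain from $(F,R)$ to $(F',R)$. If $F$ and $F'$ restrict on $Z\times\{0\}$ to the same morphism $f$, and $f$ is finite modulo all standard subgroups, the chain can be taken based.

The chain is defined over $k(c)$, where $c=(c^1,\dots,c^l)$ is an arbitrary tuple of a certain length. Each of its pairs $(F^\sharp,N)$ is of one of two kinds.
\begin{itemize}
\item \emph{Outer:} $F^\sharp(s)$ is $\Phi_s(F(s))$ or $\Phi_s(F'(s))$, for a family of automorphisms $\Phi$ defined over $\QQ(c)$.
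\item \emph{Inner:} $N\subseteq G$ and $F^\sharp=\gamma_l(b_l)\varepsilon_{c^l}(b_l)\cdots\gamma_1(b_1)\varepsilon_{c^1}(b_1)\,F_i$, with $F_i$ defined over $k$, words $\gamma_j$ in $G'$ defined over $\QQ$, and $b_j\in\QQ[S]$.
\end{itemize}
Every subscheme of length two in a level is embedded into $\CC^*$ by some $b_j$, except on the level $t=0$ in the based case.
\end{proposition}

\begin{proof}
By Lemma~\ref{letters}, there is a sequence $F=F_0,F_1,\dots,F_q=F'$ in which each term arises from the previous one by right multiplication with a letter. These morphisms need not be finite. We first make them finite by a common left factor, and then build up this factor link by link.

\emph{The left factor.} In the unbased case, let the $b_j$ be the functions $s+\nu$, where $s$ is a coordinate of $S$ and $\nu\in\{0,1,2\}$. In the based case, take the products of $t_1$ and of $t_2$ with these functions and with all monomials up to a large degree. We choose the degree so that the $b_j$ span $\chi\circ F_i-\chi\circ f$ for all $i$, all standard subgroups $M$, and all $\chi$ in a finite generating set of $\CC[G/M]$. The last assertion of the proposition is then clear. In both cases,
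\begin{equation}\label{param}
\text{if all $b_j(s)$ and $F_i(s)M$ are bounded, then $s$ is bounded.}
\end{equation}
Put $D_0=1$ and $D_j=\gamma_j(b_j)\varepsilon_{c^j}(b_j)D_{j-1}$. Here $\gamma_j$ is the elementary word in $G'$ that Lemma~\ref{push} gives for the closure of
\[
\bigcup_{i,\,M\text{ standard}}\varepsilon_{c^j}(\CC)\cdot(D_{j-1}F_i)(S)\cdot M .
\]
If $(D_jF_i)(s)M$ is bounded, then so are $b_j(s)$ and $(D_{j-1}F_i)(s)M$. Hence all $D_jF$ and $D_jF'$ are finite modulo every $M\in\mathcal M$. By \eqref{param}, all $D_lF_i$ are finite modulo every standard subgroup.

Any two registers are disjoint from a third, and every block is disjoint from some register. So links (L1) and (L2) join $(D_lF,R)$ to $(D_lF',R)$. Their pairs are inner.

\emph{Building it up.} By symmetry it remains to join $(D_{j-1}F,R)$ to $(D_jF,R)$. Write $b=b_j$, and let $\delta$ run through the partial products, from the right, of the word $\gamma_j\varepsilon_{c^j}$. We claim that for large $n$ all the morphisms
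\[
\delta(b)\cdot D_{j-1}F\cdot h(b^n)
\]
are finite modulo every product $M$ of at most eight pairwise disjoint blocks disjoint from $M_0$ and $L_0$.

Since $L_0M\in\mathcal M$, the morphism $S\times\CC\to G/M$, $(s,\lambda)\mapsto(D_{j-1}F)(s)h(\lambda)M$, is finite. So $|\lambda|$ is at most a fixed power of the size of the image. Now suppose that $\delta(b(s))(D_{j-1}F)(s)h(b(s)^n)M$ is bounded. It follows that $|b(s)|^n\le\max(1,|b(s)|)^{n_0}$, with $n_0$ independent of $n$. For $n>n_0$ we conclude that $b(s)$ is bounded, and then so is $s$. This proves the claim.

We now multiply by $h(b^n)$ using (L2). We then apply the letters of $\gamma_j\varepsilon_{c^j}$ one at a time using (L3). Before each of them we pass by (L1) to a register supplied by Proposition~\ref{split}, keeping all registers disjoint from $M_0$ and $L_0$. Finally we return to $R$ and remove $h(b^n)$. All these pairs are outer. In the based case $b$ vanishes for $t=0$, so the chain is based.
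\end{proof}

\section{Moving an embedding along a chain}\label{s.marked}

Fix a linear map $e\colon T\to Z$ and put $\pr(z,t)=z-e(t)$. For $\tau\colon Z\to T$ let
\[
Z_\tau=\{(z,t)\in S\mid t=\tau(\pr(z,t))\}.
\]
We identify $Z_\tau$ with $Z$ by means of $\pr$.

For a based chain $\mathcal C$, let $Y(\mathcal C)\subseteq Z$ be the closure of the image under $\pr$ of the union, over all pairs $(F,N)$ of $\mathcal C$, of the sets
\[
\Delta^=_N(F)\quad\text{and}\quad F^{-1}\bigl(N\cdot F(\Delta_N(F|_{t=0}))\bigr).
\]
By finiteness, the second set has dimension at most that of the first. Fix a power $J$ of the ideal of $Y(\mathcal C)$ such that $\pr^*J$ lies in the conductor of $A_N(F)[t]$ for every pair. Fix $n\ge2$ such that Lemma~\ref{denom}, in the coordinates $(\pr,t)$, applies to the morphisms $w$, $u'(\phi)u(\phi)$ and $u'(\phi)$ of all links.

We say that $\tau$ is \emph{adapted} to a chain if
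\begin{enumerate}[(A)]
\item $Z_\tau$ misses the level double loci of all its pairs; or
\item the chain is based and the coordinates of $\tau$ lie in $J^n$.
\end{enumerate}
For the rest of this section, $\tau$ is adapted to a given chain. For a pair $(F,N)$ put $g=F|_{Z_\tau}$, and let $\cc_N(F)$ be the conductor of $A_N(g)[\tau]$ in $\CC[Z]$. In case (A) this is the unit ideal. In case (B) it contains $J$.

\begin{lemma}\label{mark}
Let $(F,N)$ be a pair of the chain.
\begin{enumerate}[(i)]
\item In case (B), the zero set of $\cc_N(F)$ is $\Delta_N(F|_{t=0})$.
\item Suppose $N=N'\times E$, with $E\cong\CC^2$ acting on the right. Let $\mathfrak a\subseteq\CC[Z]$ be an ideal whose zero set lies in that of $\cc_N(F)$. Then there is $\rho\colon Z\to E$ with coordinates in $\mathfrak a$ such that $\tau_1,\tau_2\in A_{N'}(g\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The zero set is the union of the supports of the contracted subschemes of length two that lie both in $Z_\tau$ and in a level. Any contracted subscheme of length two in a level is supported over $Y(\mathcal C)$, so $\tau\circ\pr$ vanishes on it. It therefore lies in $Z_\tau$ exactly when it lies in the level $t=0$.

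(ii) Write $A=A_N(g)$ and $A_1=A[\tau]$. We claim that $A_{\mathfrak q}=(A_1)_{\mathfrak q}$ for every maximal ideal $\mathfrak q$ of $A$ that lies under a zero of $\cc_N(F)$. Only case (B) needs proof. The ideal $J$ is an ideal of $A_1$. Since $A_1=A+\tau_1A_1+\tau_2A_1$ and $\tau_i\in J^2$, we have
\[
J\subseteq(A\cap J)+J^2 .
\]
By (i) and the definition of $Y(\mathcal C)$, all points of $Z$ over $\mathfrak q$ lie in $Y(\mathcal C)$. Hence $A\cap J\subseteq\mathfrak q$, and $J_{\mathfrak q}$ lies in the Jacobson radical of $(A_1)_{\mathfrak q}$. Nakayama's lemma gives $J_{\mathfrak q}\subseteq\mathfrak q(A_1)_{\mathfrak q}$. Thus $(A_1)_{\mathfrak q}=A_{\mathfrak q}+\mathfrak q(A_1)_{\mathfrak q}$, and a second application proves the claim.

By the claim, there is $\chi\in A\cap\mathfrak a$ that equals $1$ on the support of the $A$-module $A_1/A$. With $x$ as in \eqref{slice}, put $\rho=\chi\cdot(\tau-x)$. Let $\mathfrak q$ be a maximal ideal in this support. Then $(A_1)_{\mathfrak q}=\CC[Z]_{\mathfrak q}$, and $x+\rho\equiv\tau$ modulo $\mathfrak q\CC[Z]$. So $A[x+\rho]_{\mathfrak q}=\CC[Z]_{\mathfrak q}$ by Nakayama's lemma. At every other $\mathfrak q$ we have $\tau_i\in A_{\mathfrak q}$. Hence $\tau_i\in A[x+\rho]=A_{N'}(g\rho)$.
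\end{proof}

Let $(F,N)$ be a node or the pair of a link (L1). A \emph{marked lift} of it is a morphism $r=g\rho$, where $\rho\colon Z\to N$ has coordinates in $\cc_N(F)$, such that $\tau_1,\tau_2\in A_{N'}(r)$ for some subspace $N'\subseteq N$ of codimension two. By Lemma~\ref{mark}, marked lifts exist for every $N'$.

\begin{lemma}\label{unique}
Any two marked lifts of $(F,N)$ are equivalent.
\end{lemma}

\begin{proof}
Let $r=g\rho$ and $\tilde r=g\tilde\rho$ be marked by means of $N'$ and $N''$. As $\dim N\ge4$, we may pass through a third marked lift and assume $N'+N''=N$. Write $\tilde\rho-\rho=\rho'-\rho''$, where $\rho'$ and $\rho''$ take values in $N'$ and $N''$ and have coordinates in $\cc_N(F)$. This ideal lies in $A_N(g)[\tau]$, and hence in both $A_{N'}(r)$ and $A_{N''}(\tilde r)$. By Lemma~\ref{shear}, $r\sim r\rho'=\tilde r\rho''\sim\tilde r$.
\end{proof}

\begin{proposition}\label{move}
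The marked lifts of all nodes of the chain are equivalent.
\end{proposition}

\begin{proof}
By Lemma~\ref{unique}, it suffices to find equivalent marked lifts of the two nodes of each link.

(L1) Let $N=R\times\tilde R$ and split $R=R'\times E$ into planes. Apply Lemma~\ref{mark} with $N'=R'\times\tilde R$ and $\mathfrak a=\cc_N(F)\subseteq\cc_R(F)$. This gives a marked lift of both $(F,R)$ and $(F,N)$. Do the same for $\tilde R$, and apply Lemma~\ref{unique} to $(F,N)$.

For the other two links, let $\mathfrak a$ be the intersection of the ideals $\cc_R$ of the two nodes. It satisfies the hypothesis of Lemma~\ref{mark}(ii) for the pairs of the link. This is trivial in case (A). In case (B) it follows from Lemma~\ref{mark}(i), because the two nodes agree for $t=0$ and $\psi$ commutes with $R$.

(L2) Split $R=R'\times E$ and choose $\rho$ by Lemma~\ref{mark} with $N'=L\times R'$. Then $r=g\rho$ and $r\cdot w|_{Z_\tau}$ are marked lifts of the two nodes. The ring $A_L(r)$ contains $A_{L\times R}(g)[\tau]$. So it equals $\CC[Z]$ in case (A) and contains $J$ in case (B). The two lifts are therefore equivalent by Lemma~\ref{shear}. Here we use $Z=\CC^d$ in case (A) and Lemma~\ref{denom} in case (B).

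(L3) Split $R=E_1\times E_2$ into planes and put $g_i=F_i|_{Z_\tau}$. Apply Lemma~\ref{mark} to $(\psi F_i,N_i)$, with $E=E_i$ and $N'=L_i\times E_{3-i}$, to get $\rho_i$. Put $r_i=g_i\cdot(\rho_1+\rho_2)$. Since $\psi$ commutes with $R$,
\[
\tau_1,\tau_2\in A_{L_i\times E_{3-i}}(\psi r_i)\subseteq A_{E_{3-i}}(r_i)\cap A_{L_i}(\psi r_i).
\]
So $r_i$ is a marked lift of $(F_i,R)$. The argument of (L2), applied to the left actions of $L_1$ and $L_2$, gives
\[
\psi r_1\sim u'(\phi)u(\phi)\,\psi r_1=u'(\phi)\,\psi r_2\sim\psi r_2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s.proof}

Let $f_0,f_0'\colon Z\to G$ be embeddings, defined over a countable algebraically closed field $k$. Each tuple of parameters below is chosen generic over $k$ and over all earlier tuples. Each tuple is then generic over $k$ and all the others.

\subsection{Three chains}

By Proposition~\ref{noether}, there is an automorphism $\psi$ over $\QQ$ such that $f=\psi\theta_af_0$ is finite modulo all standard subgroups. Let $u_0\colon T\to R_0$ be an isomorphism onto a product of elementary subgroups of the two blocks of $M_0$. Put
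\[
F(z,t)=f(z)u_0(t).
\]
Then $F$ embeds every level and is finite modulo every $M\in\mathcal M$. Again by Proposition~\ref{noether}, there is $\tilde\psi$ over $\QQ$ such that $\tilde F=\tilde\psi\theta_{\tilde a}F$ is finite modulo all standard subgroups. Define $f'$, $F'$ and $\tilde F'$ in the same way, with parameters $a'$ and $\tilde a'$.

Proposition~\ref{chain} gives a chain $\mathcal C$ from $(\tilde F,R)$ to $(\tilde F',R)$, with parameter $c$. Let $\Delta\subseteq S$ be the union of the level double loci of its pairs.

Only now do we choose the linear map $e$, with generic entries. Put $F^\flat(z,t)=f(\pr(z,t))u_0(t)$. Proposition~\ref{chain} gives a based chain $\mathcal C^\flat$ from $(F^\flat,R)$ to $(F,R)$, with a new generic parameter. Likewise we get $\mathcal C'^\flat$. Let $P=\Delta_{R\times R_0}(f)\cup\Delta_{R\times R_0}(f')$ and
\[
Y=Y(\mathcal C^\flat)\cup Y(\mathcal C'^\flat)\cup\overline{\pr(P\times T)} .
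\]
Note that $P\subseteq Y$ and $\Delta_R(F)\subseteq P\times T\subseteq\pr^{-1}(Y)$.

\begin{lemma}\label{small}
The sets $Y$ and $\Delta$ are small, and $\Delta\cap\pr^{-1}(Y)=\varnothing$.
\end{lemma}

\begin{proof}
We use $(*)$. Lemma~\ref{gen1}, with the parameter $a$ or $a'$, applies to $P$ and to the outer pairs of the based chains. It also applies to their inner pairs on the level $t=0$, where these restrict to $f$ or $f'$. On the other levels, Lemma~\ref{gen2} applies to the inner pairs. So $Y$ is small.

The construction of $Y$ does not involve $\tilde a$, $\tilde a'$ or $c$. Apply Lemma~\ref{gen1} with the parameter $\tilde a$ or $\tilde a'$ to the outer pairs of $\mathcal C$, and Lemma~\ref{gen2} to its inner pairs. This shows that $\Delta$ is small and misses the small set $\pr^{-1}(Y)$.
\end{proof}

\subsection{The double points at the ends of $\mathcal C$}

Fix a plane $R'\subseteq R$, and let $\pi\colon S\to G/R'$ be the finite morphism induced by $\tilde F$. Let $\bar\Sigma=\pi(\Delta_{R'}(\tilde F))$, with its reduced structure, and let $\Sigma=\pi^{-1}(\bar\Sigma)$ be the scheme-theoretic preimage. Define $\Sigma'$ likewise from $\tilde F'$.

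\begin{lemma}\label{ends}
\begin{enumerate}[(i)]
\item The morphism $\Sigma\to\bar\Sigma$ is flat of degree two. The set $\Sigma$ is small, and its tangent spaces have dimension at most $2d-\dim G+O(1)$.
\item A fiber of $\Sigma\to\bar\Sigma$ that meets $\pr^{-1}(Y)$ is supported in $\pr^{-1}(Y)$, and $t$ is not constant on it.
\item The same holds for $\Sigma'$, and $\Sigma\cap\Sigma'=\varnothing$.
\item The morphism $\pr$ is finite and injective on $\Delta\cup\Sigma\cup\Sigma'$, and it embeds the scheme $\Sigma\cup\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The subschemes of length two in the planes $\{z\}\times T$ form a family of dimension $d+4$, and $F$ embeds them. By Lemma~\ref{gen1} for $\tilde a$, none of them is contracted by $\pi$. So every fiber of $\pi$ is embedded by $(z,t)\mapsto f_0(z)$, and we may apply Lemma~\ref{gen1} for $a$.

As $3(d+2)<2(\dim G-2)$, no subscheme of length three is contracted. Thus all fibers over the reduced scheme $\bar\Sigma$ have length two, which gives flatness. The contracted subschemes of length two form a smooth scheme $X$ of dimension at most $2d-\dim G+6$. The classifying morphism $\bar\Sigma\to X$ is injective on points and on tangent spaces, since its composition with $X\to G/R'$ is the inclusion. This gives the bounds.

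(ii) By $(*)$ for $\tilde a$, such a fiber is not embedded by $F$. Having length two, it is contracted by $F$. So it is supported in $\Delta_R(F)\subseteq\pr^{-1}(Y)$, and it does not lie in a level.

(iii) The arguments are symmetric. Disjointness follows from $(*)$ for $a'$, since the construction of $\Sigma$ does not involve $a'$.

(iv) Consider the cone of secants and the cone at infinity of $\Delta\cup\Sigma\cup\Sigma'$, and the union of the tangent spaces of $\Sigma\cup\Sigma'$. These cones have dimension at most $2(2d-\dim G)+O(1)<d$, and they do not depend on $e$. So the generic plane $\ker\pr$ meets them only in $0$.
\end{proof}

\subsection{The choice of $\tau$}

\begin{proposition}\label{tau}
Let $I$ be any power of the ideal of $Y$. There is $\tau\colon Z\to T$ with coordinates in $I$ such that $Z_\tau\cap\Delta=\varnothing$ and both $\tilde F$ and $\tilde F'$ induce embeddings $Z_\tau\to G/R'$.
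\end{proposition}

\begin{proof}
We regard functions on $Z$ as functions on $S$ by means of $\pr$. By Lemmas~\ref{ends}(iv) and~\ref{rows}, there is $\tau^0\colon Z\to T$ such that $v^0=\tau^0-t$ is an elementary row on the scheme $\Delta\cup\Sigma\cup\Sigma'$. In particular $v^0$ has no zero there. We modify it over $Y$.

Put $A=\CC[\bar\Sigma]$. The trace gives a decomposition $\CC[\Sigma]=A\oplus\mathcal L$ with $\mathcal L$ invertible. So $\CC[\Sigma]^2=A^{2}\oplus\mathcal L^{\oplus2}$ is the module of sections of a vector bundle of rank four on $\bar\Sigma$, and $v^0$ is a nowhere vanishing section. Write $t=t^++t^-$ accordingly.

Let $I'$ be the ideal of the closed set $\pr(\Delta)$. By Lemmas~\ref{small} and~\ref{ends}, the zero sets of $I$ and $I'$ in $\Sigma$ have disjoint images in $\bar\Sigma$. Take ideals $\mathfrak i,\mathfrak i'\subseteq A$ with these images as zero sets, such that $\mathfrak i\subseteq I\,\CC[\Sigma]$ and $\mathfrak i'\subseteq I'\,\CC[\Sigma]$. They are comaximal. By Lemma~\ref{ends}(ii), $t^-$ vanishes nowhere modulo $\mathfrak i$.

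Modulo $\mathfrak i$, we can therefore transform
\[
v^0\ \longmapsto\ (1,0)\ \longmapsto\ (1,0)-t^-\ \longmapsto\ -t^+-t^-=-t .
\]
The first step is a product of elementary matrices over $\CC[\Sigma]/\mathfrak i\,\CC[\Sigma]$. The second is the shear given by a homomorphism $A^2\to\mathcal L^{\oplus2}$, and the third is the shear given by a homomorphism $\mathcal L^{\oplus 2}\to A^2$. Lift the off-diagonal entries and the two homomorphisms so that they vanish modulo $\mathfrak i'$. We obtain an automorphism of the vector bundle. It takes $v^0$ to a nowhere vanishing section $v$ with
\[
v\equiv-t\bmod\mathfrak i\qquad\text{and}\qquad v\equiv v^0\bmod\mathfrak i' .
\]
Do the same on $\Sigma'$.

By Lemma~\ref{small}, $I+I'=(1)$. Choose $\tau^1$ with $\tau^1\equiv0\bmod I$ and $\tau^1\equiv\tau^0\bmod I'$. On $\Sigma\cup\Sigma'$, the coordinates of $v+t-\tau^1$ lie in the ideal generated by $II'$. Since $\pr$ embeds this scheme, there is $\tau\equiv\tau^1\bmod II'$ with $\tau-t=v$ on it.

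The coordinates of $\tau$ lie in $I$, and $\tau-t=v^0$ has no zero on $\Delta$. As $v$ vanishes nowhere on $\bar\Sigma$, the subvariety $Z_\tau$ contains no fiber of $\Sigma\to\bar\Sigma$. These fibers are the only subschemes of length two that $\pi$ contracts. So the finite morphism $\pi|_{Z_\tau}$ is an embedding. The same holds for $\tilde F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose the power $I$ so high that every $\tau$ with coordinates in $I$ is adapted to both based chains. We may also assume that $I\subseteq A_{R\times R_0}(f)$ and $\pr^*I\subseteq A_R(F)$, and likewise for $f'$ and $F'$, because $I$ vanishes on the zero sets of the corresponding conductors. Take $\tau$ from Proposition~\ref{tau}.

The coordinates of $\tau$ lie in $A_R(F^\flat|_{Z_\tau})$ and in $A_R(F|_{Z_\tau})$. So these two restrictions are themselves marked lifts of the end nodes of $\mathcal C^\flat$. Lemma~\ref{shear} and Proposition~\ref{move} give
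\[
f_0\sim f\sim f\cdot u_0(\tau)=F^\flat|_{Z_\tau}\sim F|_{Z_\tau}\sim\tilde F|_{Z_\tau}.
\]
In the same way $f_0'\sim\tilde F'|_{Z_\tau}$.

Finally, $\tau$ is adapted to $\mathcal C$ by (A). Since $\tilde F|_{Z_\tau}$ and $\tilde F'|_{Z_\tau}$ induce embeddings into $G/R'$, they are marked lifts of the end nodes of $\mathcal C$. By Proposition~\ref{move} they are equivalent. Hence $f_0\sim f_0'$.
\end{proof}

\appendix

\section{Pushing a subvariety to infinity}\label{a.push}

\begin{proof}[Proof of Lemma~\ref{push}]
For a morphism $\gamma\colon\CC^*\to G$, let $\lim_\gamma W$ be the fiber over $0$ of the closure of $\{(1/\lambda,\gamma(\lambda)w)\mid w\in W\}$ in $\CC\times G$. It has dimension at most $\dim W$. It consists of the reductions of the bounded points of $\gamma(\lambda)W(K)$ with $\lambda$ unbounded. We need a word for which this limit is empty.

We first show that, for large $n$,
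\begin{equation}\label{iter}
\textstyle\lim_{\delta(\lambda)\gamma(\lambda^n)}W\subseteq\lim_\delta\lim_\gamma W .
\end{equation}
Let $p_1,\dots,p_l$ generate the ideal of $W'=\lim_\gamma W$. By the Nullstellensatz, relations $p_i(x)^k=\lambda^{-1}q_i(\lambda^{-1},x)$ hold for $x\in\gamma(\lambda)W$. Suppose that $\lambda$ is unbounded, $x\in\gamma(\lambda^n)W(K)$, and $\delta(\lambda)x$ is bounded. The size of $x$ is at most a fixed power of $|\lambda|$. Hence $|p_i(x)|\le|\lambda|^{n_0-n/k}$, with $n_0$ independent of $n$. Let $p$ be one of finitely many generators of the ideal of the closure that defines $\lim_\delta W'$. Then $p(\lambda^{-1},\delta(\lambda)x)$ is a combination of the $p_i(x)$ with fixed coefficients in $\CC[G][\lambda^{\pm1}]$. So it lies in $\mathfrak m$ for large $n$. This proves \eqref{iter}.

It therefore suffices to reach the empty set by successive limits along homomorphisms $u\colon\CC^+\to H$. The set $\lim_uW$ is invariant under $u$, and under every subgroup normalized by $u$ that preserves $W$. Going up a central series of a maximal unipotent subgroup $U$ of $H$, we may thus assume that $W$ is $U$-invariant.

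Let $\alpha$ be a simple root of a Levi subgroup of $H$, which is semisimple or trivial. A computation in $\SL_2$ gives
\[
u_{-\alpha}(\lambda)=u_\alpha(\lambda^{-1})\,s_\alpha\,\alpha^\vee(\lambda)\,u_\alpha(\lambda^{-1}),
\]
where $s_\alpha$ represents the reflection. Hence $\lim_{u_{-\alpha}}W=s_\alpha\lim_{\alpha^\vee}W$. The set $\lim_{\alpha^\vee}W$ is invariant under $U$, under $\alpha^\vee$, and under every coroot that preserves $W$. Repeat this for each simple root, conjugating $u_{-\alpha}$ by the Weyl group element accumulated so far. We arrive at a translate of a set that is invariant under a Borel subgroup of $H$. This subgroup acts freely and the set has dimension less than $\beta(H)$, so the set is empty.

The resulting word is a product of terms $u_i(\lambda^{n_i})$, in which only the integers $n_i$ depend on $W$. If $H$ is a product of factors, all $u_i$ can be taken elementary. The statement for right multiplication follows by inversion.
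\end{proof}

\section{A result on elementary rows}\label{a.rows}

A row in $A^2$ is \emph{elementary} if it is obtained from $(1,0)$ by elementary matrices. Elementary rows lift along surjections of rings. A row with an invertible entry is elementary. Consequently, a row that is elementary modulo nilpotent elements is elementary.

\begin{lemma}\label{rows}
Let $A\to A'$ be a finite homomorphism of finitely generated $\CC$-algebras that induces an injection on maximal ideals. For every $t\in A'^2$ there is $\tau\in A^2$ such that $\tau-t$ is elementary over $A'$.
\end{lemma}

\begin{proof}
We use induction on $\dim A'$, the case $A'=0$ being trivial. We may assume that $A'$ is reduced and $A\subseteq A'$. In characteristic zero, injectivity implies that $A$ and $A'$ have the same total ring of fractions. So the conductor $\cc$ satisfies $\dim A'/\cc<\dim A'$. By induction there is $\tau^0\in A^2$ such that $\tau^0-t$ is elementary modulo $\cc$. Lift it to an elementary row $v\in A'^2$. Then $\tau=v+t$ is congruent to $\tau^0$ modulo $\cc$, and so it lies in $A^2$.
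\end{proof}

\begin{thebibliography}{99}

\bibitem{AFKKZ} I.~Arzhantsev, H.~Flenner, S.~Kaliman, F.~Kutzschebauch and M.~Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. \textbf{162} (2013), 767--823.

\bibitem{BvS} J.~Blanc and I.~van Santen, \emph{Embeddings of affine spaces into quadrics}, arXiv:1702.00779.

\bibitem{Fed} T.~Fedorov, \emph{Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space}, arXiv:2612.48752.

\bibitem{FvS} P.~Feller and I.~van Santen, \emph{Uniqueness of embeddings of the affine line into algebraic groups}, arXiv:1609.02113.

\bibitem{FMSS} W.~Fulton, R.~MacPherson, F.~Sottile and B.~Sturmfels, \emph{Intersection theory on spherical varieties}, J. Algebraic Geom. \textbf{4} (1995), 181--193.

\bibitem{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. \textbf{36} (1961), 47--82.

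\bibitem{Hir} A.~Hirschowitz, \emph{Le groupe de Chow \'equivariant}, C. R. Acad. Sci. Paris S\'er. I \textbf{298} (1984), 87--89.

\bibitem{Jel} Z.~Jelonek, \emph{The extension of regular and rational embeddings}, Math. Ann. \textbf{277} (1987), 113--120.

\bibitem{Ka91} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 325--334.

\bibitem{Ka20} S.~Kaliman, \emph{Extensions of isomorphisms of subvarieties in flexible varieties}, Transform. Groups \textbf{25} (2020); arXiv:1703.08461.

\bibitem{KU} S.~Kaliman and D.~Udumyan, \emph{On automorphisms of flexible varieties}, arXiv:2008.02221.

\bibitem{Kn} D.~Knutson, \emph{Algebraic spaces}, Lecture Notes in Math. 203, Springer, 1971.

\bibitem{OAI} OpenAI, \emph{A stable coordinate that is not a coordinate in four variables}, preprint, 2026, github.com/openai/math.

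\bibitem{Qu} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem{Sr} V.~Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. \textbf{289} (1991), 125--132.

\bibitem{Sta} A.~Stavrova, \emph{Homotopy invariance of non-stable $K_1$-functors}, J. K-Theory \textbf{13} (2014), 199--248; see also \emph{Chevalley groups of polynomial rings over Dedekind domains}, arXiv:1812.04326.

\bibitem{Sus} A.~A.~Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem{Vas} L.~N.~Vaserstein, \emph{On normal subgroups of Chevalley groups over commutative rings}, T\^ohoku Math. J. \textbf{38} (1986), 219--230.

\end{thebibliography}
\end{document}
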